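\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\spd}{\mathsf{s}}
\newcommand{\one}{\mathbf{1}}

\title{Double Hurwitz numbers, random conformal structures\\ and the mixing time of flips}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
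When a branch point of a cover of the sphere moves, the source curve moves in the moduli space. Its mean square speed is the degree of a line bundle on a complete curve, and we bound this degree using double Hurwitz numbers. We draw three consequences. The flip walk on bipartite quadrangulations with $n$ faces, on a surface of any genus $g\ge1$ or on the sphere with four marked vertices, needs at least order $n^{3/2}/(\log n)^3$ steps to mix. The exponent previously known for flip walks on random maps was $5/4$. The curves counted by a simple Hurwitz number of large degree are distributed in $\Mb_g$ in a way that asymptotically does not depend on the branch points. Finally, the conformal sizes of the ramification points of a random cover have exactly the second moment exponent that the KPZ relation predicts for pure gravity.
\end{abstract}

\section{Introduction}

Hurwitz numbers count the ways in which compact Riemann surfaces can be spread over the sphere with prescribed branching. They were conceived as a tool for understanding the moduli space $\mathcal M_g$. The link became quantitative with the ELSV formula \cite{ELSV}, which led to a proof of Witten's conjecture through the asymptotics of branching graphs \cite{OP}.

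Double Hurwitz numbers allow arbitrary ramification over two points. Goulden, Jackson and Vakil \cite{GJV} wrote them as counts of lattice points attached to branching graphs and deduced that they are piecewise polynomial. Hahn \cite{Hahn}, extending work of Do and Norbury \cite{DN}, showed that the leaves of these graphs can be pruned without losing information. The questions about topological recursion and ELSV-type formulas recorded in \cite{Hahn} have since been addressed in \cite{BDKLM}.

All of these results concern the number of covers. Much less is known about the curves that are being counted. Random covers of large degree have been proposed as a model of two-dimensional gravity \cite{Zv,DPS}. Their conformal structure should then be governed by Liouville theory with $\gamma^2=8/3$ and by the KPZ relation \cite{KPZ,DuSh}. For recent work on conformal embeddings of other discrete surfaces, see \cite{HY,HWWM}.

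There is also a dynamical question. The standard way to sample a random discrete surface is to flip its edges one at a time, and the number of flips required is unknown. On the sphere, Budzinski \cite{Bud} proved a lower bound of order $n^{5/4}$ for triangulations with $n$ vertices. Caraceni and Stauffer \cite{CS} showed that the relaxation time for quadrangulations with $n$ faces lies between the orders $n^{5/4}$ and $n^{11/2}$. We know of no published lower bound with a larger exponent on any fixed surface.

The purpose of this paper is to show that one computation with double Hurwitz numbers gives information on both subjects. We prove three results.

\begin{theorem}\label{A}
In every genus $g\ge1$, the flip walk on bipartite quadrangulations with $n$ faces needs at least order $n^{3/2}/(\log n)^3$ steps to mix. The same holds on the sphere with four marked vertices.
\end{theorem}
The exact statement is Theorem \ref{thm:flip}, whose proof occupies Section \ref{sec:flip}.

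\begin{theorem}\label{B}
The distribution in $\Mb_g$ of the simply branched covers of degree $d$ is asymptotically independent of the branch points, provided that their mutual distances are at least $\exp(-o(\sqrt d))$.
\end{theorem}
The exact statement, with a rate and for all double Hurwitz numbers, is Theorem \ref{thm:equi}.

\begin{theorem}\label{C}
For a random simply branched cover of degree $d$ and genus $g\ge1$, the squares of the conformal areas of the ramification points have a sum whose mean is of order exactly $d^{-1/2}$. This is the KPZ prediction for $\gamma^2=8/3$ and for no other value.
\end{theorem}
The exact statement is Theorem \ref{thm:kpz}.

Several of the ingredients are classical. The complete curves obtained by moving one branch point were used by Harris and Morrison \cite{HaMo} to bound slopes of divisors, and the Hodge class of Hurwitz spaces is computed in \cite{KKZ}. Bounding an eigenvalue by the degree of a holomorphic map is the method of Hersch \cite{Her}, Yang and Yau \cite{YY}, and Bourguignon, Li and Yau \cite{BLY}. Deducing equidistribution from a small ratio of degrees is a principle of value distribution theory \cite{DiSi}. What we add is that the relevant degrees are as small as $d^{-1/2}$, and that they control discrete moves on uniform quadrangulations. For the second point we sum over all ramification profiles, and we use the leaves of branching graphs to vary the profile.

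We do not prove a matching upper bound for the mixing time. On the sphere our argument needs the marked vertices, so it does not improve the bound of \cite{CS} for the unmarked planar walk. We also do not prove that the distributions in Theorem \ref{B} converge as $d\to\infty$.

Section \ref{sec:prelim} collects what we need about covers, branching graphs and holomorphic discs. In Section \ref{sec:deg} we compute the degree of a Hurwitz curve. Section \ref{sec:flip} proves Theorem \ref{A}, and Section \ref{sec:equi} proves Theorems \ref{B} and \ref{C}.

\section{Preliminaries}\label{sec:prelim}

Objects are counted with weight $1/|\mathrm{Aut}|$, and the words \emph{mean} and \emph{uniform} refer to these weights. Constants $C$, and implied constants, depend only on the genus unless stated otherwise. The target sphere carries the metric $|dw|/(1+|w|^2)$, of area $\pi$.

\subsection{Hurwitz numbers}

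\begin{definition}
Let $\mu,\nu$ be partitions of $d$, put $r=2g-2+\ell(\mu)+\ell(\nu)$, and fix distinct points $b_1,\dots,b_r\in\CC^*$. A \emph{cover of type $(g,\mu,\nu)$} is a map $f:X\to\PP^1$ from a connected curve of genus $g$, with profiles $\mu$ over $0$ and $\nu$ over $\infty$, simply branched over each $b_j$ and unbranched elsewhere. Their number is $H_g(\mu,\nu)$. We do not label the points over $0$ and $\infty$. For $\mu=\nu=(1^d)$ we speak of \emph{simple} covers, and we put $h_{g,d}=H_g(1^d,1^d)/r!$.
\end{definition}

Let $h_g=\sum_d h_{g,d}q^d$ and $D=q\,\partial_q$, and let $T=qe^T$ be the tree function. Then
\[
D^2h_0=T,\qquad h_1=\tfrac1{24}\Big(\log\frac1{1-T}-T\Big),\qquad DT=\frac{T}{1-T},
\]
and for $g\ge2$ the series $h_g$ is a polynomial of degree $5g-5$ in $(1-T)^{-1}$ \cite{GJV01,Zv}. For $a>0$,
\begin{equation}\label{eq:T}
[q^d](1-T)^{-a}\sim\frac{e^d\,d^{a/2-1}}{2^{a/2}\,\Gamma(a/2)} .
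\end{equation}
In particular $h_{g,d}\asymp e^dd^{(5g-7)/2}$.

For $g=1$ we write $\Mb_g$ for $\Mb_{1,1}$, on which $\lambda=\psi=\delta/12$ is ample. For $g\ge2$ the class $\kappa_1=12\lambda-\delta$ is ample \cite{CH}. We fix an embedding $\iota$ of the coarse space of $\Mb_g$ in a projective space, given by a multiple $L$ of this ample class.

\subsection{Branching graphs and quadrangulations}

Maps $M$ with $n$ edges correspond to bicoloured quadrangulations $Q$ with $n$ faces on the same surface. The white vertices, black vertices, faces and edges of $Q$ are the vertices, faces, edges and corners of $M$. Thus $Q$ has $2n$ edges. If an edge of $Q$ has the same face on both sides, then by bipartiteness one of its endpoints has degree one. We call such an edge, and that endpoint, \emph{pendant}.

Let $N_g(n)$ be the number of rooted maps of genus $g$ with $n$ edges. By \cite{Tutte,BC86,BC91},
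\begin{equation}\label{eq:N}
N_0(n)=\frac{2\cdot3^n}{(n+1)(n+2)}\binom{2n}{n},\qquad
N_g(n)=c_g\,12^n\,n^{5(g-1)/2}\big(1+O(n^{-1/2})\big).
\end{equation}
The error term comes from the fact that the generating series is rational in $\sqrt{1-12q}$.

\begin{lemma}\label{lem:deg}
With probability $1-O(n^{-10})$, all vertices of a uniform rooted bipartite quadrangulation with $n$ faces have degree at most $C\log n$.
\end{lemma}

\begin{proof}
Suppose that the root face of $M$ has degree $k$. Join the root corner to $j=\lfloor(k-1)/24\rfloor$ of its other corners. This is injective and can be done in at least $24^j$ ways. So degree $k$ has probability at most $24^{-j}N_g(n+j)/N_g(n)\le C2^{-j}$. Now use duality and a union bound.
\end{proof}

The following gluing of strips is familiar from light-cone diagrams \cite{GW}.

\begin{construction}\label{con:X}
Give each edge $c$ of $Q$ a width $t_c>0$ and each face $e$ a height $y_e\in\RR$. Replace $c$ by the strip $0\le\operatorname{Re}u\le t_c$, with its upper end at the white endpoint of $c$. Four sides of strips lie in a face $e$. Glue them by horizontal translations, in pairs around the white corners above height $y_e$, and around the black corners below that height. Add a point for each vertex of $Q$. The result is a compact Riemann surface $X(Q,t,y)$.
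\end{construction}

The form $du$ has one simple zero in each face and a simple pole at each vertex $p$. The cylinder around $p$ has circumference $m_p=\sum_{c\ni p}t_c$. We write $|t|=\sum_c t_c$ and $X(Q,t)=X(Q,t,0)$. Scaling $(t,y)$ does not change the curve, and $X(Q,t)$ does not depend on which colour class is called white.

Two surfaces with the same $Q$ are related by a map that is affine on each strip. Its Beltrami coefficient on $c$ is a holomorphic function of the vector $t_c+i(y_{\mathrm{right}}-y_{\mathrm{left}})$ joining the zeros on the two sides of $c$. By \cite{AB} the curve depends holomorphically on these vectors. It is therefore real-analytic in $(t,y)$, and holomorphic in the position of any one zero.

\begin{proposition}\label{prop:covers}
Let $b_e=\exp(2\pi i(\theta_e+iy_e))$, for $1\le e\le n$, have distinct arguments. Consider all covers of genus $g$ and degree $d$ with these simple branch points and arbitrary profiles over $0$ and $\infty$. They correspond to the pairs $(Q,t)$ where $Q$ is bicoloured with faces labelled $1,\dots,n$, $|t|=d$, and $t_c\equiv\theta_{\mathrm{right}}-\theta_{\mathrm{left}}\pmod 1$ for every $c$. The source curve is $X(Q,t,y)$.
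\end{proposition}

\begin{proof}
Put $f=e^{2\pi iu}$ and cut $X$ along the vertical lines through the zeros of $du$. The pieces are the strips. Conversely, the congruences make $e^{2\pi iu}$ well defined on $X(Q,t,y)$.
\end{proof}

Here $M$ is the branching graph of the cover, and $t$ is the lattice point of \cite{GJV}.

\subsection{Holomorphic discs}

The energy $\En(h)=\int|\nabla h|^2$ of a holomorphic map $h$ from a curve to a projective space is a constant multiple of its area. For a complete curve it is therefore a constant multiple of its degree. There is $\varepsilon_0>0$ such that a holomorphic map on the unit disc with $\En(h)<\varepsilon_0$ satisfies
\begin{equation}\label{eq:reg}
|\nabla h(\zeta)|\le C\sqrt{\En(h)}\,/\,(1-|\zeta|);
\end{equation}
see \cite[Lemma 4.3.1]{MS}. We identify $\PP^1$ with the unit sphere in $\RR^3$ when it is the target of $h$.

\begin{lemma}\label{lem:disc}
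Let $h$ be holomorphic on the unit disc.
\begin{enumerate}
\item If $\phi$ is of class $C^2$ on the target, then the mean of $\phi\circ h$ over a circle $|\zeta|=\rho\le\frac12$ differs from $\phi(h(0))$ by at most $C\|\phi\|_{C^2}\,\En(h)$.
\item If the target is $\PP^1$ and $I$ is a boundary arc of length $\delta$, then the mean of $|h-h(0)|^2$ over $I$ is at most $C\log^2(10/\delta)\,\En(h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims are trivial if $\En(h)\ge\varepsilon_0$, so we may use \eqref{eq:reg}. The first follows from $|\Delta(\phi\circ h)|\le C\|\phi\|_{C^2}|\nabla h|^2$. For the second, integrate \eqref{eq:reg} along radii up to $|\zeta|=1-\delta/10$. By Cauchy--Schwarz, the increment over the rest of the radius has mean square at most $C\En(h)$ over $I$.
\end{proof}

\section{The degree of a Hurwitz curve}\label{sec:deg}

Fix $b_2,\dots,b_r$ and let $b_1$ vary. The covers of type $(g,\mu,\nu)$ form an unramified covering, of degree $H=H_g(\mu,\nu)$, of the complement of the \emph{special values} $a\in\{0,\infty,b_2,\dots,b_r\}$. We call its completion $\mathcal C$ the \emph{Hurwitz curve}. It is a smooth orbifold curve, possibly disconnected, and it maps to $\Mb_g$.

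Let $b_1$ be close to $a$, and draw a small circle around both points. We call the components $\gamma$ of its preimage in $X$ the \emph{pinched cycles}, and we write $m(\gamma)$ for the degree of $f$ on $\gamma$. By the local equations of admissible covers \cite{HaMu}, as $b_1\to a$ the cycle $\gamma$ becomes a node whose smoothing parameter is an $m(\gamma)$-th root of a local coordinate at $a$. Hence:
\begin{equation}\label{eq:rule}
\text{each pair $(f,\gamma)$ contributes $1/m(\gamma)$ to the degree of its boundary divisor on $\mathcal C$.}
\end{equation}

\begin{definition}
Let $g\ge1$ and fix a general point $w\in\PP^1$. If $\gamma$ bounds a disc in $X$, let $d(\gamma)$ be the number of preimages of $w$ in that disc. Otherwise put $d(\gamma)=0$. Let $\Sigma_a$ be the mean over all covers of $\sum_\gamma d(\gamma)/m(\gamma)$, where $\gamma$ runs over the pinched cycles at $a$. The \emph{speed} of the type $(g,\mu,\nu)$ is
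\[
\spd_g(\mu,\nu)=\frac rd\Big(1-\sum_a\Sigma_a\Big).
\]
\end{definition}

\begin{theorem}\label{thm:deg}
For $g\ge1$ we have $\deg_{\mathcal C}L\le C\,H\,\spd_g(\mu,\nu)/r$. For $g=1$ we have $\deg_{\mathcal C}\lambda=H\,\spd_1(\mu,\nu)/r$.
\end{theorem}

\begin{proof}
Let $\mathcal C'\to\mathcal C$ be the covering of degree $d$ given by the choice of a point $x\in f^{-1}(w)$. We compute the degree of $\psi$ under $\mathcal C'\to\Mb_{g,1}$.

The differential $df$ is a section of the cotangent line at $x$ of the family of nodal source curves. It vanishes only when $b_1=w$ and $x$ is the ramification point. There $f=b_1+\zeta^2$, the value $\zeta(x)$ is a local coordinate on $\mathcal C'$, and $df=2\zeta\,d\zeta$ has a simple zero. This happens once for each cover, so the cotangent line has degree $H$.

Passing to the stable one-pointed curve subtracts the divisor of nodes that cut off a subcurve of genus zero containing $x$. By \eqref{eq:rule},
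\[
\deg_{\mathcal C'}\psi=H\Big(1-\sum_a\Sigma_a\Big)=d\,H\,\spd_g(\mu,\nu)/r .
\]
For $g=1$ we are done, since $\psi=\lambda$.

Let $g\ge2$. On the total space of the stable pointed family, over a smooth finite cover of $\mathcal C'$, the divisor $(2g-2)x-\omega$ has degree zero on the fibres. By the Hodge index theorem its square is at most $0$. We have $\omega\cdot x=-x^2=\deg\psi$. We also have $\omega^2=\deg\kappa_1$, because forgetting $x$ contracts only rational bridges. Thus $d\deg_{\mathcal C}\kappa_1\le4g(g-1)\deg_{\mathcal C'}\psi$.
\end{proof}

The formula shows at once that $\spd_g(\mu,\nu)\le r/d$. For simple covers $r/d$ is close to $2$, but the terms $\Sigma_a$ cancel it to leading order.

\begin{proposition}\label{prop:simple}
For $g\ge1$,
\[
\spd_g(1^d,1^d)=\frac{[q^d]\big(2(1-T)Dh_g+(2g-2)h_g\big)}{[q^d]\,Dh_g}\sim\frac{2\sqrt2\;\Gamma(\frac{5g-3}2)}{\Gamma(\frac{5g-4}2)}\;d^{-1/2}.
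\]
\end{proposition}

\begin{proof}
A cycle with $d(\gamma)\neq0$ occurs only if $a=b_i$ and the two colliding branch points have the same transposition. They then create an annulus bounded by two cycles of degree one. This annulus must join a cover of genus zero and some degree $k$ to a cover of genus $g$ and degree $d-k$. For given $i$ and $k$ there are $(r-2)!\,kh_{0,k}\,(d-k)h_{g,d-k}$ such covers, and each contributes $2k$. Hence
\[
H\sum_a\Sigma_a=2(r-1)!\,[q^d]\,T\,Dh_g .
\]
Since $H=r!\,h_{g,d}$ and $r=2d+2g-2$, the formula follows. The series $Dh_g$ has a pole of order $5g-3$ at $T=1$, so \eqref{eq:T} gives the asymptotics.
\end{proof}

\begin{example}
For $g=1$ and $d=2$ the formula gives speed $2$. Directly, $H=\frac12$ and $r=4$, and there are three nodal fibres, each of multiplicity two. So $\deg\lambda=\frac1{12}\cdot6\cdot\frac12=\frac14$, which is indeed $2H/r$.
\end{example}

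\section{A lower bound for the mixing time of flips}\label{sec:flip}

\begin{definition}
For $g\ge1$ let $\mathcal Q_{g,n}$ be the set of rooted bipartite quadrangulations of genus $g$ with $n$ faces. For $g=0$ we mark in addition four distinct vertices, labelled $1,\dots,4$. A step of the \emph{flip walk} chooses a uniform edge and, with probability $\frac13$ each, rotates it clockwise, rotates it counterclockwise, or does nothing. An edge between two different faces is rotated to the next long diagonal of the hexagon that they form. A pendant edge is reattached to the other outer corner of its face. The root and the marks are carried along.
\end{definition}

These are the moves of \cite{CS}. The walk is reversible for the uniform measure.

\begin{theorem}\label{thm:flip}
For every $g\ge0$ and all large $n$, the spectral gap of the flip walk on $\mathcal Q_{g,n}$ is at most $C\,n^{-3/2}(\log n)^3$. Consequently its mixing time is at least $C^{-1}n^{3/2}(\log n)^{-3}$.
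\end{theorem}

\begin{remark}
The second claim follows from the first by \cite[Chapter 12]{LP}. Forgetting labels can only increase the gap, so the bounds also hold for planar quadrangulations in which all vertices are labelled.
\end{remark}

The idea is to give the edges random widths and to use the conformal structure of $X(Q,t)$ as a test function. A flip amounts to moving one zero of $du$ past another, and Theorem \ref{thm:deg} says that this has little effect. The remaining task is to show that the auxiliary widths have little effect as well.

\subsection{The test function}

From now on $Q$ is uniform in $\mathcal Q_{g,n}$ and the widths $t_c$ are independent exponential variables of mean one.

For $g=0$ let $z$ be the cross-ratio of the four marked poles. We identify $\Mb_{0,4}$ with the unit sphere so that permutations of the marks act by rotations. They form a dihedral group of order six, which fixes no nonzero vector.

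For $g\ge1$ let $z$ be the composition of $\iota$ with a general linear projection to $\PP^1$. For every $Q$ the curve $X(Q,t)$ is non-constant in $t$. Indeed, let the widths along a non-separating simple cycle of the dual graph tend to zero, and keep the others equal to one. The flat $\frac14$-neighbourhood of the cycle is then an annulus whose modulus tends to infinity. So for a general projection and every $Q$, the function $z(X(Q,t))$ is defined almost everywhere, real-analytic and non-constant. Its law therefore has no atoms. By Hersch's lemma \cite{Her} we may compose $z$ with a M\"obius transformation, depending on $n$, so that this law has barycentre zero on the unit sphere.

In both cases we obtain a unit vector $F(Q,t)=z(X(Q,t))\in\RR^3$ with $\EE F=0$. We put
\[
\Phi(Q)=\EE[F\mid Q].
\]
On a holomorphic family of curves over a curve, $z$ extends across isolated points of indeterminacy. On a Hurwitz curve with $g\ge1$ its degree is at most $\deg L$, whatever projection and M\"obius transformation were chosen. So the estimates below also hold, for the same $z$, with $n\pm1$ faces.

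For a face $e$, let $F_e(y)$ be the value of $z$ when $e$ has height $y$ and all other faces have height zero. Put
\[
J_e=\int_\RR|\partial_yF_e(y)|^2\,dy ,
\]
where the integrand is set to zero at points of indeterminacy.

\begin{proposition}\label{prop:energy}
We have $\EE\sum_eJ_e\le Cn^{-1/2}$.
\end{proposition}

\begin{proof}
Label the faces at random. Fix $b_2,\dots,b_n$ on the unit circle and a degree $d$. Let $\mathcal C$ be the union of the Hurwitz curves of all types of genus $g$ and degree $d$ with $r=n$, and let $H$ be the total number of these covers. For $g=0$ the covers carry four marked points over $\{0,\infty\}$.

By Proposition \ref{prop:covers} and conformality, the energy of $z$ on $\mathcal C$ is at least a constant times $H$ times the mean of $J_1$. This mean is taken over the argument of $b_1$ and over the admissible pairs $(Q,t)$. For each $Q$ the admissible $t$ are the points of a translate of $\ZZ^{2n}$ in the simplex $|t|=d$. Hence, as $d\to\infty$, the pair $(Q,t/d)$ converges in law to the pair $(Q,t/|t|)$ of our exponential model. The function $|t|J_1$ is scale-invariant and lower semicontinuous. Moreover $|t|$ is independent of $t/|t|$, and $\EE|t|^{-1}=1/(2n-1)$. Fatou's lemma gives
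\begin{equation}\label{eq:fatou}
(2n-1)\,\EE J_1=\EE\big[\,|t|J_1\big]\le C\liminf_{d\to\infty}\frac dH\deg_{\mathcal C}z .
\end{equation}

We describe the pinched cycles at $a=0$ in terms of the edge $1$ of the map $M$. If this edge is not a loop, one cycle surrounds the edge and its two endpoints. If it is a loop, one cycle runs along each of its sides, and the degree of that cycle is the sum of the widths of the corners on that side of the vertex. Every other pinched cycle surrounds a single vertex. The cycles at $a=\infty$ are described by duality. We use that a sum of $j\ge2$ of our widths has mean reciprocal $1/(j-1)$.

\emph{Positive genus.} By Theorem \ref{thm:deg}, $\frac dH\deg z\le C(1-\Sigma_0-\Sigma_\infty)$, where the means are now over all covers. Suppose that the edge $1$ is a loop which separates a planar map with $k$ edges from a map of genus $g$ with $n'=n-1-k$ edges. This has probability $2N_0(k)N_g(n')/N_g(n)$. Both cycles along the loop bound discs, and for both of them $d(\gamma)$ is the sum of the $2k+1$ widths on the planar side.

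Let $j$ and $j'$ be the root degrees of the two maps. The two cycles have degrees equal to sums of $j+1$ and $j'+1$ widths. In the exponential model the means of $d(\gamma)/m(\gamma)$ are therefore $2k/j$, to be read as $1$ if $k=0$, and $(2k+1)/j'$. Over rooted maps, the mean of $2k/j$ is the mean number of vertices, which is $(k+2)/2$ by duality. In the same way the mean of $1/j'$ is $(n'+2-2g)/(4n')$. The value $a=\infty$ contributes the same amount. By Fatou's lemma again, the right side of \eqref{eq:fatou} is at most $CB_n$, where
\begin{equation}\label{eq:B}
B_n=1-\sum_{k}\frac{N_0(k)N_g(n')}{N_g(n)}\Big(2(k+2)+(2k+1)\frac{n'+2-2g}{n'}\Big).
\end{equation}
All terms of this sum are non-negative. By \eqref{eq:N}, the term with index $k\le n/2$ equals
\[
12^{-k-1}N_0(k)(4k+5)\big(1+O(k/n+n^{-1/2})\big).
\]
Tutte's formula gives $\sum_k12^{-k}N_0(k)=\frac43$ and $\sum_k12^{-k}(k+2)N_0(k)=4$. Hence $\sum_k12^{-k-1}N_0(k)(4k+5)=1$, and the terms of this series are $O((k+1)^{-3/2})$. It follows that $B_n\le Cn^{-1/2}$.

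\emph{Genus zero.} By \eqref{eq:rule}, $\deg z$ is the sum of $1/m(\gamma)$ over the pinched cycles that separate the marks $\{1,2\}$ from $\{3,4\}$. At $a=b_i$ such a cycle requires two edges of width less than one. This affects a proportion $O_n(d^{-2})$ of the covers, which is negligible in \eqref{eq:fatou}.

At $a=0$ there are two possibilities. The edge $1$ may join two marked vertices, which has probability $O(n^{-2})$. Otherwise it is a loop, and one of its sides contains exactly two marks, and hence $k\ge1$ edges. The expected number of such sides is at most
\[
C\sum_k\frac{N_0(k)N_0(n-1-k)}{N_0(n)}\cdot\frac{(k+1)^2(n+1-k)^2}{n^4}\le Cn^{-3/2}.
\]
In both cases $m(\gamma)$ is a sum of at least two widths. By dominated convergence, the mean of $d/m(\gamma)$ then has a limit that is at most $2n-1$. The value $a=\infty$ is dual. So the right side of \eqref{eq:fatou} is again at most $Cn^{-1/2}$.

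In every genus we obtain $\EE J_1\le Cn^{-3/2}$, and there are $n$ faces.
\end{proof}

\begin{example}
In genus one we can check \eqref{eq:B} against the relation $\lambda=\delta/12$. Counting non-separating loops with \eqref{eq:rule} gives
\[
B_n=\frac{(2n-1)(n-1)N_0(n-1)}{6N_1(n)} .
\]
With $N_0(k)=1,2,9,54$ for $k=0,\dots,3$ and $N_1(n)=1,20,307$ for $n=2,3,4$, both expressions yield $B_2=1$, $B_3=\frac34$ and $B_4=\frac{189}{307}$.
\end{example}

\subsection{Changing the widths}

Moving zeros never changes the circumferences $m_p$. To change them we attach a leaf to the branching graph and remove it again in a different way.

\begin{construction}\label{con:discs}
Let $p$ be a vertex of $Q$, and let $Z_p\subset X(Q,t)$ be the half-infinite cylinder between height zero and $p$. Let $u\in Z_p$ and $s>0$.
\begin{enumerate}
\item \emph{Splitting}, for $s<m_p$. Cut along the vertical rays from $u$ and from $u+s$ to $p$. Reglue so that $p$ becomes two poles, of circumferences $s$ and $m_p-s$.
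\item \emph{Grafting.} Cut along the vertical ray from $u$ to $p$. Cut the cylinder $\CC/s\ZZ$ along a ray with the same direction and initial height, and glue the two slits crosswise. The free end of this cylinder is a new pole.
\end{enumerate}
If $p$ is marked, the mark may be given to either of the two poles involved.
\end{construction}

Each operation creates one new zero. It produces a surface $X(Q^+,t^+,y)$ with $n+1$ faces, in which only the new face has nonzero height. As $u\to p$, the operation replaces a shrinking disc around $p$ by another disc with at most one mark, so the curve tends to $X(Q,t)$. We thus obtain holomorphic discs, parametrized by $Z_p\cup\{p\}$ and centred at $X(Q,t)$. Let $S_t(p,s)$ and $G_t(p,s)$ be the energies of $z$ on the splitting disc and on the grafting disc, summed over the choices for the mark.

\begin{lemma}\label{lem:SG}
We have
\[
\EE\sum_p\Big(\int_0^{m_p}S_t(p,s)\,ds+\int_0^\infty e^{-s}G_t(p,s)\,ds\Big)\le Cn^{-1/2}.
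\]
\end{lemma}

\begin{proof}
Consider the map that sends $(Q,t,p,s,\operatorname{Re}u)$ to $(Q^+,t^+)$ with its new face. It has bounded multiplicity. It only subdivides widths, and in the case of grafting it adds the width $s$. So it is piecewise linear with Jacobian $\pm1$. We have $|t^+|=|t|$ for splitting and $|t^+|=|t|+s$ for grafting. The energy of a disc is at most the integral of $2J_e$ over $\operatorname{Re}u$, where $e$ is the new face. Since $|\mathcal Q_{g,n+1}|\le C|\mathcal Q_{g,n}|$, the claim follows from Proposition \ref{prop:energy} for $n+1$ faces.
\end{proof}

Call $(Q,t,s)$ \emph{tame} if $s\le K\log n$, if $\deg p+m_p\le K\log n$ for all $p$, and if $t_c\ge n^{-10}$ for all $c$. Choose $K$ large and let $s$ be exponential. By Lemma \ref{lem:deg}, tameness then fails with probability $O(n^{-9})$. As $|F|=1$, the triples that are not tame contribute $O(n^{-2})$ to the sums of squared differences below, and we ignore them.

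For an edge $c$ with white endpoint $p$ and black endpoint $p'$, put
\[
R(c,s)=S_{t+s\one_c}(p,s)+G_t(p,s)+G_t(p',s).
\]
For tame triples $\sum_{c\ni p}(1+t_c)\le K\log n$. In the first term of $R$ we substitute $t'=t+s\one_c$, which turns the density $e^{-|t|-s}$ into $e^{-|t'|}$ and restricts $s$ to $(0,t'_c)$. Lemma \ref{lem:SG} then gives
\begin{equation}\label{eq:R}
\EE\sum_c(1+t_c)\int_0^\infty e^{-s}R(c,s)\,\one_{\mathrm{tame}}\,ds\le Cn^{-1/2}\log n .
\end{equation}

For $0<x<t_c$, replace $c$ by two parallel edges of widths $x$ and $t_c-x$ that enclose a pendant edge of width $s$. Let $Y^\circ(x)$ and $Y^\bullet(x)$ be the resulting surfaces with a white and with a black pendant vertex. As $x$ varies:
\begin{itemize}
\item $Y^\circ(x)$ traces a boundary arc of the splitting disc at $p$ centred at $X(Q,t+s\one_c)$;
\item $Y^\circ(x)$ also traces a boundary arc of the grafting disc at $p'$ centred at $X(Q,t)$;
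\item $Y^\bullet(x)$ traces a boundary arc of the grafting disc at $p$ centred at $X(Q,t)$.
\end{itemize}
For tame triples, Lemma \ref{lem:disc}(2) shows that on each of these arcs the mean square distance of $z$ from its value at the centre is at most
\begin{equation}\label{eq:arc}
C(\log n)^2R(c,s).
\end{equation}

\begin{lemma}\label{lem:width}
We have
\[
\EE\sum_c(1+t_c)\int_0^\infty e^{-s}\,|F(Q,t+s\one_c)-F(Q,t)|^2\,ds\le Cn^{-1/2}(\log n)^3 .
\]
\end{lemma}

\begin{proof}
Compare both values with $z(Y^\circ(x))$, average over $x$, and apply \eqref{eq:arc} and \eqref{eq:R}.
\end{proof}

Let $V_c(Q)$ be the expectation, given $Q$, of the variance of $F$ in the single variable $t_c$. For two independent exponential variables, the minimum $x$ and the distance $s$ between them have joint density $2e^{-2x-s}$. So Lemma \ref{lem:width} implies
\begin{equation}\label{eq:V}
\EE\sum_cV_c(Q)\le Cn^{-1/2}(\log n)^3 .
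\end{equation}

\subsection{The effect of a flip}

Write $Q^{c,\pm}$ for the two rotations of the edge $c$.

\begin{lemma}\label{lem:flip}
We have $\EE\sum_{c,\pm}|\Phi(Q)-\Phi(Q^{c,\pm})|^2\le Cn^{-1/2}(\log n)^3$.
\end{lemma}

\begin{proof}
\emph{Pendant edges.} A pendant flip exchanges the quadrangulations underlying $Y^\circ$ and $Y^\bullet$, built on an edge $c$ of some $Q^-$ with $n-1$ faces. We give both the same widths, whose density is $e^{-|t|-s}\,dt\,ds\,dx$.

Use the first and the third of the discs listed above. In both of them the pendant vertex tends to $p$ at the centre. If the pendant vertex is marked, we therefore regard its mark as sitting at $p$ in $Q^-$. This is impossible only if $p$ is marked as well. The expected number of such edges is $O(1/n)$, so we may ignore them. By \eqref{eq:arc},
\[
\int_0^{t_c}\big|z(Y^\circ(x))-z(Y^\bullet(x))\big|^2dx\le Ct_c\Big((\log n)^2R(c,s)+|F(Q^-,t+s\one_c)-F(Q^-,t)|^2\Big).
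\]
Jensen's inequality, together with \eqref{eq:R} and Lemma \ref{lem:width} for $n-1$ faces, bounds the total contribution of pendant flips as required.

\emph{Other edges.} Let $c$ separate two different faces $e$ and $e'$, and let $U$ be the set of their edges, so that $|U|\le7$. Let $A$ be the event that $t_c\le1$ and that all other widths in $U$ lie in $[3,4]$. Its probability is bounded below by an absolute constant. On $A$ we perform the following motion, for some $0<|y|<1$. We lift the zero $e$ to height $y$, move it horizontally by $2$ in the direction of $e'$, and return it to height zero.

Every width changes by at most $2$, so only the strip $c$ collapses. When it does, the two zeros are at different heights, and the holomorphic family of curves continues. A new strip opens between them, and its final width is $2-t_c$. The new strip is one of the other two diagonals of the hexagon. To see this, use the local model $du=(\zeta^2-\epsilon)\,d\zeta$ for two nearby zeros. Their difference in $u$ is proportional to $\epsilon^{3/2}$, so a half-turn of this difference rotates the configuration by $\pi/3$. The two signs of $y$ give the two rotations. Fix the sign, and let $Q'$ be the result.

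At each stage of the horizontal motion, the widths are obtained from $t$ by a piecewise affine injection with Jacobian $\pm1$ that preserves $|t|$. In particular, the final widths $t'$ have the exponential law on $Q'$ conditioned on an event $A'$. This event has the same probability as $A$ and involves only the widths in $U$.

Now bound $|F(Q,t)-F(Q',t')|$ by the integral of the derivative of $z$ along the three segments of the motion, and average over $|y|\in(0,1)$. The horizontal and vertical derivatives have the same norm, because $z$ is holomorphic in the position of $e$. Cauchy--Schwarz gives
\[
\big|\EE[F\mid Q,A]-\EE[F\mid Q',A']\big|^2\le C\big(\EE[J_e\mid Q]+\EE[J_e\mid Q']\big).
\]
By Cauchy--Schwarz and the Efron--Stein inequality for the widths in $U$,
\[
\big|\EE[F\mid Q,A]-\Phi(Q)\big|^2\le C\sum_{c'\in U}V_{c'}(Q),
\]
and the same holds for $Q'$ and $A'$. Each rotation is a bijection on pairs consisting of a quadrangulation and a non-pendant edge. Each face and each edge occurs in these bounds for a bounded number of edges $c$. Summing, we conclude by Proposition \ref{prop:energy} and \eqref{eq:V}.
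\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flip}]
By the Efron--Stein inequality and \eqref{eq:V},
\[
\EE|F-\Phi|^2\le Cn^{-1/2}(\log n)^3 .
\]
Since $|F|=1$ and $\EE F=0$, the variances of the three coordinates of $\Phi$ add up to $1-o(1)$. A step of the walk performs each rotation of each edge with probability $1/(6n)$. By Lemma \ref{lem:flip}, the Dirichlet forms of the three coordinates add up to at most $Cn^{-3/2}(\log n)^3$. One of the coordinates therefore has Rayleigh quotient at most $Cn^{-3/2}(\log n)^3$.
\end{proof}

\section{Equidistribution of Hurwitz covers and connection to the KPZ relation}\label{sec:equi}

Let $g\ge1$ and fix a type $(g,\mu,\nu)$. For branch points $b=(b_1,\dots,b_r)$, let $\pi_b$ be the law in $\Mb_g$ of the source of a uniform cover. Let $\overline\pi$ be the mean of $\pi_b$ when the $b_j$ are independent and uniform on the sphere. Let $\delta_j$ be the distance from $b_j$ to the nearest of $0$, $\infty$ and the other $b_i$. For simple covers, $0$ and $\infty$ may be omitted from this list.

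\begin{theorem}\label{thm:equi}
For every $b$, and every $C^2$ function $\phi$ on the projective space containing $\Mb_g$,
\[
|\pi_b(\phi)-\overline\pi(\phi)|\le C\,\|\phi\|_{C^2}\;\spd_g(\mu,\nu)\cdot\frac1r\sum_{j=1}^r\log\frac{10}{\delta_j}.
\]
Here $\spd_g(\mu,\nu)\le r/d$ for all types, and $\spd_g(1^d,1^d)\le Cd^{-1/2}$.
\end{theorem}

\begin{example}
For simple covers branched over the $r$-th roots of unity, the error is $O(d^{-1/2}\log d)$. The same bound holds for any configuration whose mutual distances are at least a fixed negative power of $d$.
\end{example}

\begin{proof}[Proof of Theorem \ref{thm:equi}]
Put $\spd=\spd_g(\mu,\nu)$ and assume $\|\phi\|_{C^2}\le1$. Let $\rho_j$ be the uniform measure on the circle of radius $\delta_j/10$ around $b_j$. We change the law of the branch points one at a time, first from a point mass to $\rho_j$, and then from $\rho_j$ to normalized area. For every position of the other points, Theorem \ref{thm:deg} bounds the energy of $\iota$ on the Hurwitz curve of $b_j$ by $CH\spd/r$.

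During the first round, the disc of radius $\delta_j/2$ around $b_j$ contains no other branch point. The covers over it form disjoint holomorphic discs in the Hurwitz curve. By Lemma \ref{lem:disc}(1), replacing $b_j$ by $\rho_j$ changes the mean of $\phi$ by at most $C\spd/r$.

For the second round, regard $\pi_b(\phi)$ as a continuous function of $b_j\in\PP^1$. Its Laplacian is $1/H$ times the push-forward of the Laplacian of $\phi\circ\iota$ on the Hurwitz curve. This is a signed measure of total variation at most $C\spd/r$. The difference between $\rho_j$ and normalized area is the Laplacian of a continuous function bounded by $C\log(10/\delta_j)$. Integrating by parts, we see that this replacement changes the mean by at most $C\spd\,r^{-1}\log(10/\delta_j)$. Summing over $j$ proves the inequality. The last assertion is Proposition \ref{prop:simple}.
\end{proof}

We finish by measuring how large the pieces of a cover appear in its conformal structure. Let $\omega_1,\dots,\omega_g$ be holomorphic differentials on $X$ that are orthonormal for $\frac i2\int\omega\wedge\overline{\omega'}$. Rotate the target so that $b_j=0$, and write $f=\zeta^2$ near the ramification point $c_j$.

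\begin{definition}
The \emph{conformal area} of $c_j$ is $\alpha_j=\sum_k|(\omega_k/d\zeta)(c_j)|^2$.
\end{definition}

This is the density of the Bergman metric in the coordinate $\zeta$. On a torus, with a flat coordinate of total area one, it equals $2/|f''(c_j)|$.

\begin{theorem}\label{thm:kpz}
Let $f$ be a uniform simple cover of genus $g\ge1$ and degree $d$, with independent uniform branch points. Then
\[
\EE\sum_{j=1}^r\alpha_j^2\asymp d^{-1/2}.
\]
For $g=1$, let $\tau$ be the modulus of $X$ and let $m_{\mathrm{hyp}}$ be the hyperbolic probability measure on $\mathcal M_{1,1}$. For every $d\ge2$ and every bounded measurable $\phi$,
\[
\EE\Big[\phi(\tau)\sum_{j=1}^r\alpha_j^2\Big]=\frac4{\pi^2}\,\spd_1(1^d,1^d)\int\phi\,dm_{\mathrm{hyp}},
\qquad \spd_1(1^d,1^d)\sim\frac4{\sqrt{2\pi d}} .
\]
\end{theorem}

\begin{remark}
For a surface made of about $d$ cells, the KPZ relation \cite{KPZ,DuSh} predicts that the sum of the $x$-th powers of their conformal areas has mean of order $d^{1-\Delta}$, where
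\[
x=\frac{\gamma^2}4\Delta^2+\Big(1-\frac{\gamma^2}4\Big)\Delta .
\]
The theorem gives $\Delta=\frac32$ at $x=2$, which forces $\gamma^2=\frac83$. The identity for $g=1$ shows that this moment is not carried by degenerate tori.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:kpz}]
Let $\Omega$ be the period matrix of $X$, let $v_1,\dots,v_g$ be the normalized differentials, and put $Y=\operatorname{Im}\Omega$. Rauch's formula \cite{KK} reads
\[
\partial_{b_1}\Omega_{kl}=\pi i\,\frac{v_k}{d\zeta}(c_1)\,\frac{v_l}{d\zeta}(c_1).
\]
Hence the curvature form $-\frac i{2\pi}\partial\bar\partial\log\det Y$ of $\lambda$ pulls back to
\[
\frac1{4\pi}\operatorname{tr}\big(Y^{-1}\,\partial_{b_1}\Omega\;Y^{-1}\,\overline{\partial_{b_1}\Omega}\big)\,dA(b_1)=\frac\pi4\,\alpha_1^2\,dA(b_1),
\]
where $dA$ is area on the target. Its integral over the Hurwitz curve is $\deg\lambda$ \cite{Mum}. The target has area $\pi$, so
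\begin{equation}\label{eq:alpha}
\EE\sum_j\alpha_j^2=\frac4{\pi^2}\cdot\frac{r\deg_{\mathcal C}\lambda}H .
\end{equation}

Since $L$ is ample, $\deg\lambda\le C\deg L$. The upper bound now follows from Theorem \ref{thm:deg} and Proposition \ref{prop:simple}. For the lower bound, $12\lambda-\delta$ is nef, so $12\deg\lambda$ is at least the degree of the divisor of non-separating nodes. Such a node arises over each of the $r-1$ other branch points by joining two sheets of a cover of genus $g-1$. By \eqref{eq:rule}, this divisor has degree $2(r-1)!\binom d2h_{g-1,d}$. Therefore
\[
\frac{r\deg\lambda}H\ge\frac{d(d-1)\,h_{g-1,d}}{12\,h_{g,d}}\asymp d^{-1/2}.
\]

For $g=1$ the curvature form is a constant multiple of the hyperbolic area form. The Hurwitz curve covers almost every point of the $j$-line the same number of times. So inserting $\phi(\tau)$ multiplies \eqref{eq:alpha} by $\int\phi\,dm_{\mathrm{hyp}}$. Theorem \ref{thm:deg} and Proposition \ref{prop:simple} give the constant.
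\end{proof}

\end{document}
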